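\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{bp}{A branch point version of Fomin's identity}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Loop-erased walks and non-Hermitian matrices]
{Loop-erased walks and non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Planar loop-erased walks which are conditioned to be disjoint are known to
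produce eigenvalue statistics on the boundary of a domain. We show that
unconditioned walks produce the statistics of non-Hermitian random matrices in
the interior, at the points where they merge. The subtree of the uniform
spanning tree of the disc spanned by $2N+1$ boundary points has exactly $N$
branch points at which all three branches carry an odd number of leaves. We
compute their joint law. If the boundary points come from the circular
orthogonal ensemble, it is the law of the eigenvalues of an $N\times N$ corner
of a Haar unitary matrix of size $N+1$. We also show that the triple points of
the wired continuum tree, selected by a rule involving only fair coins, are
distributed as the zeros of the Gaussian power series, and that the set of all
triple points is a disjoint union of four such zero sets. These results come
from a version of Fomin's identity for branch points, valid on every planar
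network.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fomin's identity \cite{Fomin} expresses non-intersection probabilities of
planar loop-erased walks as determinants, and so links these walks to random
matrices. A first example was found by Sato and Katori \cite{SK}. Arista and
O'Connell \cite{AO} obtained ensembles of Cauchy type and the Circular
Orthogonal Ensemble (COE), and proposed a wider study of the relations between
random matrices, SLE and the associated combinatorial models. Berestycki, Lis,
Liu and Peltola \cite{BLLP} have since proved that $n$ disjoint arms of a
uniform spanning tree end at COE points and are driven by Dyson's Brownian
motion, as predicted by Cardy \cite{Cardy}. In these works the walks are
conditioned not to meet, and the eigenvalues lie on a curve. Here we let the
walks merge and study the places where they do so. This leads to
two-dimensional spectra: the eigenvalues of truncated unitary matrices, and
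their limit, the zeros of the Gaussian power series.

\subsection{Determinant formulas for branch points}\label{sec:introdet}

Let $\D$ be the open unit disc. By a \emph{planar network} we mean a finite
triangulation $G$ of $\overline\D$, possibly with curved edges, together with
a Markov chain which moves along its edges. The chain is stopped on the set
$\partial G$ of boundary vertices, which it reaches almost surely from every
vertex. It need not be reversible and it need not use every edge, so that the
square lattice is included by adding unused diagonals. We write $h(x,y)$ for
the probability that the chain started at $x$ is stopped at $y\in\partial G$.
Points of the circle are ordered by their argument in $[0,2\pi)$.

Wilson's algorithm \cite{Wilson} assembles loop-erased trajectories of the
chain into a random spanning forest, in which each vertex $x$ is joined to a
\emph{root} $Y(x)\in\partial G$. A face is a \emph{triple face} if its three
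vertices have distinct roots. The dual of the forest is a tree with one leaf
for each boundary edge, and the triple faces are the branch points of the
subtree spanned by these leaves. For simple random walk, the forest and its
dual are the wired and the free uniform spanning tree.

Now mark an odd number of boundary edges. The roots of a triple face cut the
circle into three arcs, and we call the face \emph{odd} if each of these arcs
contains an odd number of marked edges. Let $\mathcal O$ be the set of odd
faces. If paths are drawn in the dual tree towards one marked leaf from all the
others, and two paths annihilate when they merge, then $\mathcal O$ is the set
of annihilation points.

\begin{bp}
Suppose that $2N+1$ edges are marked, and that they cut $\partial G$ into arcs
$I_0,\dots,I_{2N}$ in counterclockwise order. Then there are exactly $N$ odd
faces. If the face $f_i$ has vertices $x_i,x_i',x_i''$ in counterclockwise
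order, then
\begin{equation}\label{eq:det}
\PP\big(\mathcal O=\{f_1,\dots,f_N\}\big)=
\det\begin{pmatrix}h(x_i',I_a)-h(x_i,I_a)\\ h(x_i'',I_a)-h(x_i,I_a)
\end{pmatrix}_{1\le i\le N,\ 1\le a\le 2N},
\end{equation}
where each $i$ contributes two consecutive rows.
\end{bp}

A marking can be encoded by signs $s_y=\pm1$, $y\in\partial G$. The edge
between consecutive vertices $y<y'$ is marked if $s_y\neq s_{y'}$, and the edge
from the last vertex to the first is marked if their signs agree. Each marking
of odd size arises from exactly two choices of signs, and a triple face with
roots $a<b<c$ is odd if and only if its signs \emph{alternate}, that is,
$s_a\ne s_b\ne s_c$. For independent random signs, $\mathcal O$ is a Pfaffian
point process (Theorem \ref{thm:identity}).

\subsection{Scaling limits}\label{sec:introscaling}

Let
\[
P_z(\theta)=\frac1{2\pi}\frac{1-|z|^2}{|e^{\ii\theta}-z|^2},\qquad
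Pg(z)=\int_0^{2\pi}P_z(\theta)g(e^{\ii\theta})\,d\theta .
\]
We consider a sequence of planar networks $G^\delta$, $\delta\to0$. Let
$o^\delta$ be a vertex nearest to the origin and put
$\mu^\delta=h^\delta(o^\delta,\cdot)$. We assume that, for every compact set
$L\subset\D$:
\begin{itemize}
\item[(A1)] the largest diameter of a face meeting $L$ tends to zero;
\item[(A2)] for each arc $A$ of the circle, $h^\delta(x,A)-P\one_A(x)\to0$
uniformly over vertices $x\in L$;
\item[(A3)] there is a constant $C_L$ such that
$h^\delta(x,y)\le C_L\,\mu^\delta(y)$ for all vertices $x\in L$, all
$y\in\partial G^\delta$ and all small $\delta$.
\end{itemize}
Conditions (A2) and (A3) hold whenever the stopped chains converge to stopped
Brownian motion (Lemma \ref{lem:ip}). We identify each face $f$ with an
arbitrary point $z_f\in f$. Given distinct points $w_0,\dots,w_{2N}$ in
counterclockwise order on the circle, we mark the edges which separate the sets
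$\partial G^\delta\cap[w_a,w_{a+1})$, where $w_{2N+1}=w_0$. These sets are
non-empty for small $\delta$, by (A2).

\subsection{Connections to random matrix theory}\label{sec:intrormt}

Our first result gives the law of the odd branch points for any number of
leaves. It shows that the spanning tree transforms a classical ensemble with
$\beta=1$ on the circle into a classical ensemble with $\beta=2$ in the disc.

\begin{theorem}\label{thm:A}
Assume {\rm(A1)} and {\rm(A2)}, and let $N\ge1$.

{\rm(i)} For fixed $w_0,\dots,w_{2N}$, the $N$ odd faces, listed in uniformly
random order, converge in law to the distribution on $\D^N$ with density
\begin{equation}\label{eq:gas}
p_w(z)=\frac{1}{N!\,\pi^{2N}}\,
\frac{\prod_{a<b}|w_a-w_b|\ \prod_{i<j}|z_i-z_j|^2\
\prod_{i,j=1}^N(1-z_i\bar z_j)}{\prod_{i=1}^N\prod_{a=0}^{2N}|z_i-w_a|^2}.
\end{equation}

{\rm(ii)} If $w_0,\dots,w_{2N}$ are the eigenvalues of a COE matrix which is
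independent of the forest, then the odd faces converge in law to the
eigenvalues of the $N\times N$ upper left corner of a Haar distributed matrix
in $U(N+1)$.
\end{theorem}

In the second result no matrix ensemble is put in. Let $\mathcal Z$ be the zero
set in $\D$ of
\[
\sum_{j\ge0}\alpha_jz^j,\qquad
\alpha_0,\alpha_1,\dots\ \text{independent standard complex Gaussians}.
\]
Peres and Vir\'ag \cite{PV} proved that $\mathcal Z$ is the determinantal point
process with the Bergman kernel
\[
K(z,z')=\frac1{\pi(1-z\overline{z'})^2}
\]
with respect to Lebesgue measure. It is also the large $N$ limit of the
eigenvalues in Theorem \ref{thm:A}(ii), see \cite{Krishnapur}.

\begin{theorem}\label{thm:B}
Assume {\rm(A1)--(A3)}, and give each tree of the forest an independent fair
sign. Then the triple faces with alternating signs converge in law, for the
vague topology on $\D$, to $\mathcal Z$.
\end{theorem}

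The third result is an identity in the continuum. The wired uniform spanning
tree of $\D$ has a conformally invariant scaling limit whose branches are
radial SLE$(2)$ curves \cite{Schramm,LSW}. Let $Q$ be the set of points of $\D$
with rational coordinates, and for $q\in Q$ let the root $Y(q)\in\partial\D$ be
the endpoint of the branch from $q$. The \emph{basin} of a root $y$ is the
closure in $\D$ of $\{q\in Q:Y(q)=y\}$. A \emph{triple point} is a point which
belongs to at least three basins.

\begin{theorem}\label{thm:C}
Almost surely, the triple points of the wired continuum tree form a locally
finite subset of $\D$, and each of them lies in exactly three basins. Give the
roots independent fair signs.

{\rm(i)} The set of triple points with alternating signs has the law of
$\mathcal Z$.

{\rm(ii)} The set of all triple points can be partitioned, as a measurable
function of the tree and the signs, into four sets each of which has the law of
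$\mathcal Z$.
\end{theorem}

The closest earlier results concern a single branch point. The case $N=1$ of
Theorem \ref{thm:A}(i), on the square lattice, is due to Kenyon \cite{Kenyon}.
Kenyon and Wilson \cite{KW} found the lattice statistics near such a point, and
Ding, Liu and Wu \cite{DLW} related a tripod in the uniform spanning tree to
three-sided radial SLE$(2)$. In one space dimension, the positions at a fixed
time of annihilating Brownian motions form the Pfaffian process of real
eigenvalues of the real Ginibre ensemble \cite{TZ}; Pfaffian formulas for
annihilation on acyclic planar graphs are given in \cite{Sniady}. We know of no
earlier identification of branch points of a spanning tree with complex
eigenvalues or with zeros of a random analytic function.

\subsection{Organisation of the paper}

Sections \ref{sec:background} and \ref{sec:identity} are combinatorial. The
first recalls planar duality and Fomin's identity, and the second proves the
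branch point version. Section \ref{sec:scaling} contains the two estimates
needed for scaling limits, both of which involve only one branch point. We
prove Theorem \ref{thm:A} in Section \ref{sec:circular}, and Theorems
\ref{thm:B} and \ref{thm:C} in Section \ref{sec:gaf}. Two explicit calculations
are left to the appendix.

\section{Spanning forests and Fomin's identity}\label{sec:background}

\subsection{Wilson's algorithm and the dual tree}

Fix a planar network. A \emph{spanning forest} is a choice of one outgoing edge
at each interior vertex which creates no cycle. The random forest $F$ has
probability proportional to the product of the transition probabilities of its
edges. The path in $F$ from $x$ to $Y(x)$ is the \emph{branch} from $x$; if
$x\in\partial G$ then $Y(x)=x$. By Wilson's theorem \cite{Wilson}, the branches
from $x_1,x_2,\dots$ can be generated in turn, by running independent copies of
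the chain until they hit $\partial G$ or an earlier branch, and erasing their
loops chronologically.

The \emph{dual tree} has a vertex in each face and a vertex on each boundary
edge. We reserve the word \emph{leaf} for the latter. Its edges are the duals
of the edges of $G$ not in $F$. It is a tree by the usual duality for spanning
trees on the sphere, applied after joining $\partial G$ to an extra vertex
outside the disc.

Suppose that $n\ge3$ boundary edges are marked, with $n$ of either parity, and
that they cut $\partial G$ into arcs $I_0,\dots,I_{n-1}$ in counterclockwise
order. We say that a vertex $x$ has \emph{colour} $a$ if $Y(x)\in I_a$.

\begin{lemma}\label{lem:planar}
{\rm(i)} If a triple face has vertices $x,x',x''$ in counterclockwise order,
then $Y(x),Y(x'),Y(x'')$ are in counterclockwise order.

{\rm(ii)} The faces with three different colours are the branch points of the
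subtree spanned by the marked leaves. Their triples of colours are distinct,
and are the triangles of a triangulation of the polygon with vertices
$0,\dots,n-1$.
\end{lemma}

\begin{proof}
The three branches from a triple face $f$ are disjoint paths to the circle,
which gives (i). They cut the complement of $f$ into three regions. The dual
tree does not cross them, so its three components at $f$ contain, respectively,
the leaves on the three arcs between the roots. All three arcs contain a marked
edge exactly when the colours are different. If two vertices of a face have the
same root, then the region between their branches contains no leaf, and the
face is not a branch point. Finally, a trivalent plane tree with $n$ leaves is
dual to a triangulation of the $n$-gon. The triangle dual to a branch point is
formed by the three gaps between its three groups of leaves, and these gaps are
its colours.
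\end{proof}

Marking every edge shows that a triple face is determined by its three roots.

\subsection{Fomin's identity in the exterior algebra}

Let $(e_y)$ be the standard basis of $\R^{\partial G}$, and put
\[
\xi_x=e_{Y(x)},\qquad h_x=\E\,\xi_x=\sum_y h(x,y)e_y .
\]
Fomin's identity \cite[Theorem 7.1]{Fomin} states the following. Let
$X_1,\dots,X_m$ be independent stopped trajectories from distinct interior
vertices $x_1,\dots,x_m$, with loop-erasures $LE(X_i)$, and let
$y_1,\dots,y_m\in\partial G$ be distinct. Then $\det(h(x_i,y_j))$ equals
\[
\sum_{\rho\in S_m}\sgn(\rho)\,
\PP\big(X_i\text{ ends at }y_{\rho(i)}\text{ for all }i,\
X_j\cap LE(X_i)=\emptyset\text{ for }i<j\big).
\]
We will use it in the following form.

\begin{proposition}[Fomin]\label{prop:fomin}
For any vertices $x_1,\dots,x_m$,
\[
\E\,[\xi_{x_1}\wedge\dots\wedge\xi_{x_m}]=h_{x_1}\wedge\dots\wedge h_{x_m}.
\]
\end{proposition}

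\begin{proof}
Both sides vanish if a vertex is repeated, and a boundary vertex contributes
the same deterministic factor to each. For distinct interior vertices, Wilson's
theorem identifies the probability in Fomin's identity with
$\PP(Y(x_i)=y_{\rho(i)}\text{ for all }i)$. Hence the coefficients of
$e_{y_1}\wedge\dots\wedge e_{y_m}$ on the two sides agree.
\end{proof}

For $a,b,c\in\partial G$ write
\[
[a,b,c]=(e_b-e_a)\wedge(e_c-e_a)=e_a\wedge e_b+e_b\wedge e_c+e_c\wedge e_a .
\]
For a face $f$ with vertices $x,x',x''$ in counterclockwise order, define
\[
\omega_f=[Y(x),Y(x'),Y(x'')],\qquad
\bar\omega_f=(h_{x'}-h_x)\wedge(h_{x''}-h_x).
\]
Then $\omega_f=0$ unless $f$ is a triple face. If $f$ has roots $a<b<c$, then
$\omega_f=[a,b,c]$ by Lemma \ref{lem:planar}(i). Expanding the product and
applying Proposition \ref{prop:fomin} to each term gives, for any faces
$f_1,\dots,f_k$,
\begin{equation}\label{eq:factor}
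\E\,[\omega_{f_1}\wedge\dots\wedge\omega_{f_k}]
=\bar\omega_{f_1}\wedge\dots\wedge\bar\omega_{f_k}.
\end{equation}

\section{Branch point version of Fomin's identity}\label{sec:identity}

We now find linear functionals which turn the product on the left of
\eqref{eq:factor} into the indicator of an event. For an alternating bilinear
form $S$ on a vector space, let $\langle\,\cdot\,\rangle_S$ be the linear
functional on its even exterior powers given by
\[
\langle a_1\wedge\dots\wedge a_{2k}\rangle_S=\Pf\big(S(a_i,a_j)\big)_{i,j=1}^{2k}.
\]

\subsection{Triangulations of an odd polygon}

Let $N\ge1$. Let $\varepsilon_0,\dots,\varepsilon_{2N}$ be the standard basis
of $\R^{2N+1}$, let $V$ be the subspace of vectors with coordinate sum zero,
and put
\[
\tau=(\varepsilon_1-\varepsilon_0)\wedge\dots\wedge(\varepsilon_{2N}-\varepsilon_0).
\]
To a triangle $t=\{a<b<c\}$ in the polygon with vertices $0,\dots,2N$ we attach
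the form
$[t]=(\varepsilon_b-\varepsilon_a)\wedge(\varepsilon_c-\varepsilon_a)$. These
forms also underlie the Pfaffian matrix-tree theorem of Masbaum and Vaintrob
\cite{MV}. The sides of $t$ have \emph{lengths} $b-a$, $c-b$ and $2N+1-(c-a)$,
and we call $t$ \emph{odd} if all three lengths are odd.

\begin{lemma}\label{lem:polygon}
There is an alternating form $\sigma$ on $V$ such that every triangulation $T$
of the polygon has the following properties.
\begin{itemize}
\item[(i)] $T$ contains exactly $N$ odd triangles.
\item[(ii)] For $t_1,\dots,t_N\in T$, the product
$[t_1]\wedge\dots\wedge[t_N]$ equals $\tau$ if the $t_i$ are distinct and odd,
and is zero otherwise.
\item[(iii)] For $k\ge1$ and $t_1,\dots,t_k\in T$, the number
$\langle[t_1]\wedge\dots\wedge[t_k]\rangle_\sigma$ equals $1$ if the $t_i$ are
distinct and odd, and is zero otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
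(i) Each of the $2N-1$ triangles has one or three sides of odd length. Each of
the $2N+1$ sides of the polygon has length one, and each of the $2N-2$
diagonals has odd length in exactly one of its two triangles. So the number $r$
of odd triangles satisfies $(2N-1)+2r=4N-1$, and $r=N$.

(ii) Suppose that the product is non-zero. The $t_i$ are then distinct. Fix one
of them, with side lengths $\ell_1,\ell_2,\ell_3$, and let $k_j$ be the number
of the others lying beyond its $j$th side. The difference vectors of the
polygon cut off by that side span a space of dimension $\ell_j$. This space
contains two vectors from each of the $k_j$ triangles, as well as the side
itself, and these vectors are linearly independent because the product is
non-zero. Thus $2k_j+1\le\ell_j$. Summed over $j$, both sides give $2N+1$.
Hence $\ell_j=2k_j+1$ and the triangle is odd.

It remains to evaluate the product of the $N$ odd triangles. Since diagonals
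cancel,
\[
\Omega:=\sum_{t\in T}[t]=\sum_{a\in\mathbb Z/(2N+1)}\varepsilon_a\wedge\varepsilon_{a+1}
\]
does not depend on $T$. Put $v_a=\varepsilon_a-\varepsilon_{a-1}$ for
$1\le a\le2N$. The triangulation by the diagonals from $0$ gives
$\Omega=\sum_{a<b}v_a\wedge v_b$. An antisymmetric matrix of even size with all
entries above the diagonal equal to one has Pfaffian one, so
\[
\Omega^N/N!=v_1\wedge\dots\wedge v_{2N}=\tau .
\]
On the other hand, the forms $[t]$ commute and have square zero, so
$\Omega^N/N!$ is the sum of their products over the subsets of $T$ of size $N$.
Only the set of odd triangles can contribute, which proves (ii).

(iii) As $\Omega^N\ne0$, there is a basis of $V$ in which
$\Omega=\sum_{j=1}^Np_j\wedge q_j$. Let $\sigma(p_i,q_j)=\delta_{ij}$ and
$\sigma(p_i,p_j)=\sigma(q_i,q_j)=0$. For $k\le N$ and
$\alpha\in\bigwedge^{2k}V$ we have
\[
\alpha\wedge\frac{\Omega^{N-k}}{(N-k)!}=\langle\alpha\rangle_\sigma\,\frac{\Omega^N}{N!},
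\]
as one checks on products of basis vectors. Take
$\alpha=[t_1]\wedge\dots\wedge[t_k]$, expand $\Omega=\sum_{t\in T}[t]$ on the
left, and use (i) and (ii). If $k>N$, the product vanishes and there are no $k$
distinct odd triangles.
\end{proof}

\subsection{The law of the odd faces}

Given faces $f_i$ with vertices $x_i,x_i',x_i''$ in counterclockwise order,
define signed measures on $\partial G$ by
\[
d_{2i-1}=h(x_i',\cdot)-h(x_i,\cdot),\qquad d_{2i}=h(x_i'',\cdot)-h(x_i,\cdot).
\]
We write $\sgn(y,y')$ for $1$, $0$ or $-1$ according as $y<y'$, $y=y'$ or
$y>y'$.

\begin{theorem}\label{thm:identity}
Consider any planar network.

{\rm(i)} If $2N+1$ edges are marked, then there are exactly $N$ odd faces and
\eqref{eq:det} holds.

{\rm(ii)} Suppose that the marking is given by signs $s_y$ with means $m_y$,
which are independent of each other and of the forest. Put
\[
S_m(d,d')=\frac14\sum_{y,y'\in\partial G}\sgn(y,y')\,(1-m_ym_{y'})\,d(y)d'(y').
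\]
Then, for any faces $f_1,\dots,f_k$,
\begin{equation}\label{eq:pf}
\PP(f_1,\dots,f_k\text{ are distinct and odd})
=\Pf\big(S_m(d_i,d_j)\big)_{i,j=1}^{2k}.
\end{equation}
\end{theorem}

\begin{remark}
Part (ii) includes deterministic markings, for which $m_y=s_y$. Fair signs
correspond to a marking chosen uniformly among all those of odd size.
\end{remark}

\begin{proof}
Fix a marking with $2N+1$ edges. Let $\Pi$ be the linear map sending $e_y$ to
$\varepsilon_a$ for $y\in I_a$, extended to exterior powers. By Lemma
\ref{lem:planar}, the faces with three colours correspond bijectively to the
triangles of a triangulation. For such a face $\Pi\omega_f=[t]$, where $t$ is
its triangle, and for all other faces $\Pi\omega_f=0$. The side lengths of $t$
count the marked edges between the roots of $f$, so $f$ is odd exactly when $t$
is. Lemma \ref{lem:polygon} shows that $|\mathcal O|=N$ and that
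\[
\Pi(\omega_{f_1}\wedge\dots\wedge\omega_{f_N})
=\one\{\mathcal O=\{f_1,\dots,f_N\}\}\,\tau .
\]
Take expectations and use \eqref{eq:factor}. Since
$\Pi d_j=\sum_{a=1}^{2N}d_j(I_a)(\varepsilon_a-\varepsilon_0)$, the coefficient
of $\tau$ is the determinant in \eqref{eq:det}.

For (ii), first fix the signs. For boundary vertices $a<b<c$,
\[
\langle[a,b,c]\rangle_{S_s}
=\tfrac14\big((1-s_as_b)+(1-s_bs_c)-(1-s_as_c)\big)
=\one\{s_a\ne s_b\ne s_c\}.
\]
By Lemma \ref{lem:polygon}(iii) with $k=1$, this is also the value of
$\langle\Pi[a,b,c]\rangle_\sigma$. The forms $[a,b,c]$ span the second exterior
power of the space of vectors with coordinate sum zero. Therefore
$S_s=\sigma(\Pi\,\cdot\,,\Pi\,\cdot\,)$ on that space, and Lemma
\ref{lem:polygon}(iii) gives
\[
\langle\omega_{f_1}\wedge\dots\wedge\omega_{f_k}\rangle_{S_s}
=\one\{f_1,\dots,f_k\text{ are distinct and odd}\}.
\]
(If $N=0$, then $S_s$ vanishes and there are no odd faces.) Averaging over the
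forest by \eqref{eq:factor} gives \eqref{eq:pf} with $S_s$ in place of $S_m$.
Finally, for distinct $y_1,\dots,y_{2k}$, each term of the Pfaffian
$\langle e_{y_1}\wedge\dots\wedge e_{y_{2k}}\rangle_{S_s}$ is a product over
disjoint pairs. By independence,
$\E\langle\,\cdot\,\rangle_{S_s}=\langle\,\cdot\,\rangle_{S_m}$.
\end{proof}

\section{Estimates for a single branch point}\label{sec:scaling}

For a function $\varphi$ on $\overline\D$, let
\[
\Theta^\delta(\varphi)=\sum_f\varphi(z_f)\,\bar\omega_f
=\E\sum_f\varphi(z_f)\,\omega_f .
\]
By Theorem \ref{thm:identity}, all correlations of the odd faces are obtained
by multiplying these two-forms. In this section we find their limit. No
convergence of discrete derivatives is needed, because positivity allows us to
use a degree argument, in the spirit of Tutte's barycentric embedding
\cite{Tutte}.

\subsection{A tiling of the triangle}

Let $\Delta$ be the triangle of non-negative vectors in $\R^3$ with coordinate
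sum one.

\begin{lemma}\label{lem:tiling}
Split $\partial G$ into non-empty arcs $A_1,A_2,A_3$ in counterclockwise order,
let $g:\partial G\to(0,\infty)$, and put
\[
H(x)=\Big(\sum_{y\in A_j}h(x,y)g(y)\Big)_{j=1,2,3}.
\]
For a face $f$ with vertices $x,x',x''$ in counterclockwise order,
\begin{multline}\label{eq:three}
\det\big(H(x),H(x'),H(x'')\big)\\
=\E\big[g(Y(x))g(Y(x'))g(Y(x''));\ f\text{ has three colours}\big].
\end{multline}
Moreover, almost every point of $\Delta$ lies in the cone spanned by
$H(x)$, $H(x')$, $H(x'')$ for exactly one face.
\end{lemma}

\begin{proof}
Identity \eqref{eq:three} follows from Proposition \ref{prop:fomin} and Lemma
\ref{lem:planar}(i). Divide $H(x)$ by its coordinate sum, and extend to a
continuous map $\overline\D\to\Delta$ which is affine in barycentric
coordinates on each face. The circle is mapped once around $\partial\Delta$, so
the map has degree one. By \eqref{eq:three}, no face has its orientation
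reversed. A point which is not on the image of an edge therefore has exactly
one preimage.
\end{proof}

\subsection{Convergence}

For functions $g,g'$ on the circle, define a linear functional on two-forms by
$(e_y\wedge e_{y'})[g,g']=g(y)g'(y')-g(y')g'(y)$. A \emph{step function} is a
linear combination of indicators of arcs $[w,w')$. We write
$\partial_1,\partial_2$ for the real partial derivatives, $dz$ for Lebesgue
measure on $\D$, and
$J(u,v)=\partial_1u\,\partial_2v-\partial_2u\,\partial_1v$.

\begin{proposition}\label{prop:conv}
Assume {\rm(A1)} and {\rm(A2)}. For $\varphi\in C(\overline\D)$ and step
functions $g,g'$,
\[
\lim_{\delta\to0}\Theta^\delta(\varphi)[g,g']=2\int_\D\varphi\,J(Pg,Pg')\,dz .
\]
\end{proposition}

\begin{remark}
For two adjacent arcs this is Kenyon's law for the branch point of a tripod
\cite{Kenyon}, here under weaker hypotheses.
\end{remark}

\begin{proof}
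Both sides are alternating and bilinear, and vanish if $g$ is constant. Step
functions are spanned by the constants and the indicators of the nested arcs
$[1,w)$. So it suffices to take $g=\one_{A_1}$ and $g'=\one_{A_2}$, where
$A_1,A_2,A_3$ partition the circle in counterclockwise order. Then
$\omega_f[g,g']$ is the indicator that $f$ is the unique face $f^\delta$ with
three colours, and
$\Theta^\delta(\varphi)[g,g']=\E\,\varphi(z_{f^\delta})$.

Let $H^\delta:\overline\D\to\Delta$ be the map from the proof of Lemma
\ref{lem:tiling}, with weight identically one. By \eqref{eq:three},
$\PP(f^\delta=f)$ is the proportion of $\Delta$ covered by $H^\delta(f)$. We
may thus realise $f^\delta$, for all $\delta$ at once, as the face whose image
contains a uniform point $p\in\Delta$.

By (A1) and (A2), $H^\delta$ converges locally uniformly in $\D$ to
$H=(P\one_{A_j})_{j=1,2,3}$. Map $\D$ conformally onto the upper half-plane so
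that the arcs become $(-\infty,0)$, $(0,1)$ and $(1,\infty)$. The coordinates
of $\pi H(z)$ are then the angles of the triangle with vertices $0,z,1$, and
\[
J(H_1,H_2)=\frac{\operatorname{Im}z}{\pi^2|z|^2|z-1|^2}>0 .
\]
Hence $H$ is a diffeomorphism of $\D$ onto the interior of $\Delta$, with
$J(H_1,H_2)>0$. If $B\subset\D$ is a closed disc centred at $H^{-1}(p)$, then
$H(\partial B)$ winds around $p$. So does $H^\delta(\partial B)$ for small
$\delta$, which implies that $p\in H^\delta(B)$ and that $f^\delta$ meets $B$.
Thus $z_{f^\delta}\to H^{-1}(p)$ almost surely, and this limit has density
$2J(H_1,H_2)$.
\end{proof}

\subsection{Domination}

\begin{proposition}\label{prop:dom}
Assume {\rm(A3)}, and let $L\subset\D$ be compact. For small $\delta$ and
boundary vertices $y_1<y_2<y_3$,
\[
\sum_{f\subset L}\PP(f\text{ has roots }y_1,y_2,y_3)
\le6\,C_L^3\,\mu^\delta(y_1)\mu^\delta(y_2)\mu^\delta(y_3).
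\]
\end{proposition}

\begin{proof}
In Lemma \ref{lem:tiling}, choose arcs with $y_j\in A_j$, and let $g$ equal $1$
at the $y_j$ and $\eta>0$ elsewhere. By \eqref{eq:three}, the probability
attached to $f$ is at most six times the volume of the tetrahedron with
vertices $0,H(x),H(x'),H(x'')$. These tetrahedra have disjoint interiors, and
for $f\subset L$ they lie in the box $\prod_j[0,C_L\mu^\delta(y_j)+\eta]$. Let
$\eta\to0$.
\end{proof}

We end the section with the standard verification of our assumptions.

\begin{lemma}\label{lem:ip}
Assume {\rm(A1)}. Suppose that, whenever $x^\delta\to z\in\D$, the stopped
chain from $x^\delta$ converges in law, as a curve up to reparametrisation, to
Brownian motion from $z$ stopped on $\partial\D$. Then {\rm(A2)} and {\rm(A3)}
hold.
\end{lemma}

\begin{proof}
Condition (A2) follows from convergence of the endpoints. For (A3), let
$x\in L$ and $h^\delta(x,y)>0$. The connected component of $x$ in
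$\{h^\delta(\cdot,y)\ge h^\delta(x,y)\}$ contains $y$, since otherwise the
chain would leave it almost surely, contradicting optional stopping. With
probability at least $c_L>0$, the chain from $o^\delta$ surrounds $L$ before it
is stopped, and by planarity it then visits this component. The strong Markov
property gives $\mu^\delta(y)\ge c_Lh^\delta(x,y)$.
\end{proof}

\section{Circular and truncated ensembles}\label{sec:circular}

For $z\in\D^N$ and $w_0,\dots,w_{2N}$ on the circle, let $D(z,w)$ be the
determinant of size $2N+1$ whose column $a$ has entries
\[
1,\quad\frac1{w_a-z_1},\quad\frac1{\bar w_a-\bar z_1},\quad\dots,\quad
\frac1{w_a-z_N},\quad\frac1{\bar w_a-\bar z_N}.
\]

\subsection{Fixed boundary points}

\begin{proof}[Proof of Theorem \ref{thm:A}{\rm(i)}]
Let $Z_1,\dots,Z_N$ be the odd faces in uniformly random order, and let
$\varphi_1,\dots,\varphi_N\in C(\overline\D)$. Put $I_a=[w_a,w_{a+1})$ and
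$u_a=P\one_{I_a}$. By \eqref{eq:det},
\[
N!\,\E\prod_i\varphi_i(Z_i)
=\sum_{f_1,\dots,f_N}\prod_i\varphi_i(z_{f_i})\,\det\big(d_j(I_a)\big)_{j,a=1}^{2N}.
\]
Expand the determinant along its $N$ pairs of rows. The sum becomes a fixed
polynomial in the numbers $\Theta^\delta(\varphi_i)[\one_{I_a},\one_{I_b}]$. We
apply Proposition \ref{prop:conv} and reverse the expansion, obtaining
\[
\E\prod_i\varphi_i(Z_i)\longrightarrow\int_{\D^N}\prod_i\varphi_i(z_i)\,p(z)\,dz,
\qquad
p(z)=\frac{2^N}{N!}\det\begin{pmatrix}\partial_1u_a(z_i)\\ \partial_2u_a(z_i)\end{pmatrix}.
\]
The function $p$ is integrable, since each $J(u_a,u_b)$ is a linear combination
of tripod densities. By the Stone--Weierstrass theorem, $(Z_1,\dots,Z_N)$
converges in law on $\overline\D{}^N$, and $p$ is the density of the limit. In
particular $p\ge0$.

The harmonic measure of an arc satisfies
\[
\partial_zu_a(z)=\frac1{2\pi\ii}\Big(\frac1{w_a-z}-\frac1{w_{a+1}-z}\Big),
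\qquad\partial_{\bar z}u_a=\overline{\partial_zu_a}.
\]
Passing from the rows $\partial_1,\partial_2$ to the rows
$\partial_z,\partial_{\bar z}$ produces a factor $-2\ii$ for each $i$. Taking
differences of consecutive columns in $D$ then gives
\begin{equation}\label{eq:pD}
p(z)=\frac{c_N}{N!\,\pi^{2N}}\,D(z,w),
\end{equation}
where $c_N$ has modulus one and depends only on $N$. Since $p\ge0$, Lemma
\ref{lem:cauchy} shows that $p=p_w$.
\end{proof}

\subsection{Boundary points from the COE}

The eigenvalue density of the COE of size $2N+1$ is proportional to
$\prod_{a<b}|w_a-w_b|$. By a theorem of \.Zyczkowski and Sommers \cite{ZS}, the
eigenvalue density of the $N\times N$ corner of a Haar matrix in $U(N+1)$ is
$\pi^{-N}\prod_{i<j}|z_i-z_j|^2$ on $\D^N$.

\begin{proof}[Proof of Theorem \ref{thm:A}{\rm(ii)}]
By part (i) and bounded convergence, the limiting density is the COE average of
$p_w(z)$. Write $w_a=e^{\ii\theta_a}$ with
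$0\le\theta_0<\dots<\theta_{2N}<2\pi$. On this chamber
\[
\prod_{a<b}|w_a-w_b|=\prod_{a<b}2\sin\frac{\theta_b-\theta_a}2
\]
is a constant multiple of $\det(w_a^l)_{-N\le l\le N,\,0\le a\le 2N}$. By
\eqref{eq:pD} and Andr\'eief's identity, the average is a constant multiple of
the determinant obtained by integrating each of the functions $w^l$ against
each of the functions which define the rows of $D$. With $w=e^{\ii\theta}$,
these integrals are
\begin{gather*}
\int w^l\,\frac{d\theta}{2\pi}=\one_{l=0},\qquad
\int\frac{w^l}{w-z}\,\frac{d\theta}{2\pi}=z^{l-1}\one_{l\ge1},\\
\int\frac{w^l}{\bar w-\bar z}\,\frac{d\theta}{2\pi}=\bar z^{\,-l-1}\one_{l\le-1}.
\end{gather*}
Up to the order of its rows and columns, the matrix is block diagonal, with
blocks $1$, $(z_i^{l-1})_{i,l=1}^N$ and $(\bar z_i^{\,l-1})_{i,l=1}^N$. The
limiting probability density is therefore proportional to
$\prod_{i<j}|z_i-z_j|^2$.
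\end{proof}

\section{Zeros of the Gaussian power series}\label{sec:gaf}

\subsection{Planar networks}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\varphi\in C_c(\D)$. We regard $\Theta^\delta(\varphi)$ as a signed
measure $\nu^\delta_\varphi$ on $[0,2\pi)^2$, by identifying boundary points
with their arguments and $e_y\wedge e_{y'}$ with a unit mass at $(y,y')$ minus
a unit mass at $(y',y)$. The coefficient of $e_y\wedge e_{y'}$ in $\omega_f$ is
$\pm1$ if $f$ is a triple face with $y$ and $y'$ among its roots, and is zero
otherwise. Using (A1), and summing Proposition \ref{prop:dom} over the third
root, we get
\begin{equation}\label{eq:dom}
|\nu^\delta_\varphi|\le C_\varphi\,\mu^\delta\otimes\mu^\delta .
\end{equation}
By Proposition \ref{prop:conv}, $\nu^\delta_\varphi$ converges on half-open
rectangles to the measure $\nu_\varphi$ with the bounded density
\[
2\int_\D\varphi(z)\big(\partial_1P_z(\theta)\,\partial_2P_z(\theta')
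-\partial_2P_z(\theta)\,\partial_1P_z(\theta')\big)\,dz .
\]

Take $\varphi_1,\dots,\varphi_k\in C_c(\D)$. Theorem \ref{thm:identity}(ii),
with $m=0$, gives
\begin{multline}\label{eq:moment}
\E\sum_{\substack{f_1,\dots,f_k\in\mathcal O\\ \text{distinct}}}\prod_i\varphi_i(z_{f_i})
=\big\langle\Theta^\delta(\varphi_1)\wedge\dots\wedge\Theta^\delta(\varphi_k)\big\rangle_{S_0}\\
=\frac1{4^k\,2^k}\int\Pf\big(\sgn(\theta_j-\theta_i)\big)_{i,j=1}^{2k}\,
d\big(\nu^\delta_{\varphi_1}\otimes\dots\otimes\nu^\delta_{\varphi_k}\big).
\end{multline}
Divide $[0,2\pi)$ into $M$ equal half-open intervals. The integrand is bounded,
and it is constant on each product of $2k$ different intervals. By
\eqref{eq:dom} and (A2), the remaining products contribute $O(1/M)$ as
$\delta\to0$, and the same bound holds for the limiting measures. We may
therefore pass to the limit in \eqref{eq:moment}. The result is
\[
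2^{-k}\int_{\D^k}\prod_i\varphi_i(z_i)\,
\Big\langle\bigwedge_{i=1}^k\big(\partial_1P_{z_i}\wedge\partial_2P_{z_i}\big)\Big\rangle_S\,dz,
\]
where
\begin{equation}\label{eq:S}
S(a,b)=\int_0^{2\pi}\!\!\int_0^{2\pi}\sgn(\theta'-\theta)\,a(\theta)b(\theta')\,d\theta\,d\theta' .
\end{equation}
Extend $S$ complex bilinearly. We have
$\partial_1P_z\wedge\partial_2P_z=-2\ii\,\partial_zP_z\wedge\partial_{\bar z}P_z$.
By Lemma \ref{lem:fourier}, $S$ vanishes on two derivatives of the same type,
so the Pfaffian reduces to a determinant:
\[
\Big\langle\bigwedge_{i=1}^k\big(\partial_1P_{z_i}\wedge\partial_2P_{z_i}\big)\Big\rangle_S
=(-2\ii)^k\det\big(\ii K(z_i,z_j)\big)=2^k\det\big(K(z_i,z_j)\big).
\]
Thus \eqref{eq:moment} converges to
$\int\prod_i\varphi_i(z_i)\det(K(z_i,z_j))\,dz$, which by \cite{PV} is the
corresponding factorial moment of $\mathcal Z$.

It follows that, for each $\varphi\in C_c(\D)$, all moments of
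$\sum_{f\in\mathcal O}\varphi(z_f)$ converge to those of
$\sum_{z\in\mathcal Z}\varphi(z)$. The latter variable has exponential moments,
because $\det(K(z_i,z_j))\le\prod_iK(z_i,z_i)$. So these linear statistics
converge in law, and hence so do the point processes.
\end{proof}

\subsection{The continuum tree}

Let $G^\delta$ be the union of the squares of $\delta\mathbb Z^2$ having a
corner in $\D$, with simple random walk and an unused diagonal in each square.
We carry it onto $\overline\D$ by a radial homeomorphism which moves points by
$O(\delta)$. By Donsker's theorem and Lemma \ref{lem:ip}, Theorem \ref{thm:B}
applies. The forest is the wired uniform spanning tree. After contracting the
duals of the diagonals, the dual tree is a uniform spanning tree of the dual
grid.

Schramm \cite{Schramm} encodes a tree by the set of triples consisting of two
points and the path between them, and takes limits in the Hausdorff metric. The
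\emph{trunk} of a limit is the union of its paths, each with its endpoints
removed. We use two known facts.
\begin{itemize}
\item[(F1)] The wired trees converge in law, jointly with the branches from the
vertices nearest to the points $q\in Q$ and with their roots $Y^\delta(q)$
\cite[Theorem 1.1 and Corollary 1.2]{LSW}.
\item[(F2)] In any joint subsequential limit of the wired tree and its dual,
the trunk and the dual trunk are almost surely disjoint
\cite[Theorem 11.1]{Schramm}.
\end{itemize}
The topological arguments below follow those of \cite{Schramm}.

\begin{proposition}\label{prop:continuum}
Almost surely, the triple points of the continuum tree are locally finite and
each lies in exactly three basins. Along a subsequence, the discrete and
continuum trees, with fair signs on their roots, can be coupled so that almost
surely the triple faces converge vaguely to the triple points, and the
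alternating triple faces to the alternating triple points.
\end{proposition}

\begin{proof}
Fix a countable dense subset $R$ of the circle which contains $1$. For distinct
$w,w',w''\in R$, let $z^\delta(w,w',w'')$ be the branch point of the tripod
spanned by the corresponding leaves. By compactness and Skorokhod's theorem, we
may assume that the following converge almost surely along a subsequence: the
two trees, the roots $Y^\delta(q)$, their signs, the indicators
$\one\{Y^\delta(q)=Y^\delta(q')\}$, and the points $z^\delta(w,w',w'')$. We
drop the superscript to denote limits.

\smallskip
\emph{Step 1: non-degeneracy.} By Wilson's algorithm, for $y\ne y'$,
\[
\PP\big(Y^\delta(q)=y,\ Y^\delta(q')=y'\big)\le h^\delta(q,y)\,h^\delta(q',y').
\]
By (A2), it follows that almost surely $Y(q)=Y(q')$ if and only if
$Y^\delta(q)=Y^\delta(q')$ for all small $\delta$. Also $Y(q)\notin R$ almost
surely. Hence the order of finitely many discrete roots is eventually that of
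their limits. Moreover, given the limiting tree, the limiting signs of its
distinct roots are independent and fair.

By Theorem \ref{thm:A}(i), each point $z(w,w',w'')$ lies in $\D$. We claim that
almost surely, for any four points of $R$, the four such points which they
define are not all equal. Condition on the discrete tripod of the first three
leaves, and suppose that its branch point is at distance at least $r$ from the
circle. The fourth leaf is attached where a random walk on the dual grid first
hits the tripod. To come within distance $\eta$ of the branch point, this walk
must fail to surround it in each of the dyadic annuli between radii $2\eta$ and
$r/2$. For small $\delta$ this has probability at most $C(\eta/r)^c$, with
absolute constants $C,c>0$. The point of attachment is the branch point of
another of the four tripods, and the claim follows.

From now on we fix a realisation for which (F2) and these properties hold. If
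the endpoints of an edge have different roots, its dual lies on a path of the
dual tree between two leaves. Consequently:
\begin{itemize}
\item[$(*)$] every point of $\D$ outside the dual trunk has a neighbourhood on
which $Y^\delta$ is constant for all small $\delta$.
\end{itemize}

\emph{Step 2: limits of triple faces.} Suppose that triple faces $f^\delta$
converge to $\zeta\in\D$ along a subsequence. Let $x^\delta$ be a vertex of
$f^\delta$. Along a further subsequence its branch converges to a connected set
joining $\zeta$ to the circle. Every point of this set in $\D\setminus\{\zeta\}$
belongs to the trunk. By (F2) and $(*)$, there are points $q\in Q$ arbitrarily
close to $\zeta$ such that $Y^\delta(q)=Y^\delta(x^\delta)$ for all small
$\delta$. Apply this to each vertex of $f^\delta$. Along a further subsequence,
the roots of $f^\delta$ are then $Y^\delta(q_1),Y^\delta(q_2),Y^\delta(q_3)$
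for fixed $q_j\in Q$, and $\zeta$ lies in the basins of
$Y(q_1),Y(q_2),Y(q_3)$. These roots are distinct by Step 1, so $\zeta$ is a
triple point.

\smallskip
\emph{Step 3: approximation of triple points.} Suppose that $\zeta$ lies in the
basins of three distinct roots, and let $w,w',w''\in R$ separate these roots.
We show that $z(w,w',w'')=\zeta$. Every disc around $\zeta$ eventually contains
vertices of all three colours. By $(*)$, $\zeta$ is in the dual trunk. Each leg
of the tripod separates one pair of colours, so there are discs $B^\delta$,
shrinking to $\zeta$, which meet two different legs.

Suppose that $z(w,w',w'')\ne\zeta$. Follow these two legs from the branch point
until they first meet $B^\delta$, and close up by a chord of $B^\delta$. This
gives a Jordan curve in $\D$ which encloses a vertex of the face at the branch
point. The branch of the forest from that vertex does not cross the dual tree,
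so it passes through $B^\delta$ on its way to the circle. Its endpoints stay
away from $\zeta$. Thus $\zeta$ is also in the trunk, contradicting (F2).

\smallskip
\emph{Step 4: multiplicities.} If a point lay in four basins, we could separate
their roots by four points of $R$. By Step 3 the four tripods would all branch
at that point, contradicting Step 1. So each triple point lies in exactly three
basins. By Step 3 it is a limit of triple faces. By Steps 1 and 2, any triple
faces converging to it eventually have as roots the discrete approximations of
its three roots, and hence have its pattern of signs. Since a triple face is
determined by its roots, two distinct triple faces cannot converge to the same
point of $\D$ along any subsequence. By a diagonal argument, this also prevents
triple points from accumulating in $\D$. Together with Step 2, this proves the
proposition.
\end{proof}

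\begin{proof}[Proof of Theorem \ref{thm:C}]
The first assertion and part (i) follow from Proposition \ref{prop:continuum}
and Theorem \ref{thm:B}.

For (ii), join two roots if their basins share a triple point. By Step 4 above
and Lemma \ref{lem:planar}(ii), every finite subgraph of this countable graph
is contained in a triangulated polygon. It therefore has a proper colouring
with labels $1,2,3$, and by compactness so has the whole graph. Take the first
such colouring in the lexicographic order given by an enumeration of $Q$. It is
a measurable function of the tree.

Let $s^0=s$, and for $j=1,2,3$ let $s^j$ be obtained from $s$ by reversing the
signs of the roots with label $j$. Given the tree, each $s^j$ consists of
independent fair signs. By (i), the set $\mathcal Z_j$ of triple points which
are alternating for $s^j$ has the law of $\mathcal Z$. The roots $a<b<c$ of a
triple point have three different labels, so the pair
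$(s^j_as^j_b,\,s^j_bs^j_c)$ takes each value in $\{\pm1\}^2$ once as $j$ runs
from $0$ to $3$. Hence each triple point belongs to exactly one of
$\mathcal Z_0,\dots,\mathcal Z_3$.
\end{proof}

\begin{remark}
The triple points therefore have intensity $4/(\pi(1-|z|^2)^2)$, which is one
point per hyperbolic area $\pi$, the area of an ideal triangle. Results on
$\mathcal Z$ now apply to the tree. For example, by \cite{PV}, the number of
alternating triple points in $\{|z|<r\}$ is distributed as a sum of independent
Bernoulli variables with means $r^2,r^4,r^6,\dots$.
\end{remark}

\section{Conclusions}

Applied to the vertices of interior faces, Fomin's identity determines the
joint law of the points at which planar loop-erased walks annihilate. In the
scaling limit, this gives a geometric construction of the truncated unitary
ensemble from the COE, and of the zeros of the Gaussian power series from
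SLE$(2)$ curves and fair coins.

Our formulas describe each of the four sets in Theorem \ref{thm:C}, but not
their joint law. It is also natural to ask whether the Ginibre ensemble, or
truncations by several rows and columns, admit a similar construction. In a
multiply connected domain the orientation argument of Lemma \ref{lem:planar}
fails, and one may expect twisted determinants, like those of the affine
identity in \cite{AO}, to be needed.

\appendix
\section{}

\begin{lemma}\label{lem:cauchy}
The determinant of Section \ref{sec:circular} satisfies
\[
|D(z,w)|=\frac{\prod_{a<b}|w_a-w_b|\,\prod_{i<j}|z_i-z_j|^2\,
\prod_{i,j=1}^N(1-z_i\bar z_j)}{\prod_{i,a}|z_i-w_a|^2}.
\]
\end{lemma}

\begin{proof}
By continuity, assume that no $z_i$ is zero, and put $z^*=1/\bar z$. For
$|w|=1$,
\[
\frac1{\bar w-\bar z}=-z^*-\frac{(z^*)^2}{w-z^*}.
\]
Let $(\zeta_1,\dots,\zeta_{2N})=(z_1,z_1^*,\dots,z_N,z_N^*)$. Row operations
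and Cauchy's determinant formula, with one pole at infinity, give
\[
|D|=\prod_i|z_i|^{-2}\,
\frac{\prod_{a<b}|w_a-w_b|\,\prod_{j<l}|\zeta_j-\zeta_l|}{\prod_{a,j}|w_a-\zeta_j|}.
\]
Now substitute
\[
|w-z^*|=\frac{|w-z|}{|z|},\qquad
|z_i^*-z_j^*|=\frac{|z_i-z_j|}{|z_iz_j|},\qquad
|z_i-z_j^*|=\frac{|1-z_i\bar z_j|}{|z_j|}.
\]
The total power of each $|z_i|$ is $-2+(2N+1)-(N-1)-N=0$, and the remaining
factors are those stated.
\end{proof}

\begin{lemma}\label{lem:fourier}
For the form \eqref{eq:S} and $z,\zeta\in\D$,
\begin{gather*}
S(\partial_zP_z,\partial_\zeta P_\zeta)
=S(\partial_{\bar z}P_z,\partial_{\bar\zeta}P_\zeta)=0,\\
S(\partial_zP_z,\partial_{\bar\zeta}P_\zeta)=\ii K(z,\zeta).
\end{gather*}
\end{lemma}

\begin{proof}
For a non-zero integer $j$,
\[
\int_0^{2\pi}\sgn(\theta'-\theta)\,e^{-\ii j\theta}\,d\theta
=\frac{2\ii}{j}\big(e^{-\ii j\theta'}-1\big).
\]
Hence $S(e^{-\ii j\theta},e^{\ii l\theta})=(4\pi\ii/j)\,\delta_{jl}$ for
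non-zero integers $j,l$. Moreover
\[
\partial_zP_z(\theta)=\frac1{2\pi}\sum_{j\ge1}jz^{j-1}e^{-\ii j\theta},
\]
and $\partial_{\bar z}P_z$ is its complex conjugate. The first two pairings
therefore vanish, and the third equals
$(\ii/\pi)\sum_{j\ge1}j(z\bar\zeta)^{j-1}=\ii K(z,\zeta)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} J. Arista and N. O'Connell, \emph{Loop-erased walks and random
matrices}, J. Stat. Phys. \textbf{177} (2019), 528--567.

\bibitem{BLLP} N. Berestycki, M. Lis, M. Liu and E. Peltola, \emph{Uniform
spanning trees and random matrix statistics}, arXiv:2512.20540.

\bibitem{Cardy} J. Cardy, \emph{Stochastic Loewner evolution and Dyson's
circular ensembles}, J. Phys. A \textbf{36} (2003), L379--L386.

\bibitem{DLW} J. Ding, M. Liu and H. Wu, \emph{Tripod in uniform spanning tree
and three-sided radial SLE$_2$}, arXiv:2511.11151.

\bibitem{Fomin} S. Fomin, \emph{Loop-erased walks and total positivity}, Trans.
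Amer. Math. Soc. \textbf{353} (2001), 3563--3583.

\bibitem{Kenyon} R. Kenyon, \emph{Long-range properties of spanning trees},
J. Math. Phys. \textbf{41} (2000), 1338--1363.

\bibitem{KW} R. W. Kenyon and D. B. Wilson, \emph{The Green's function on the
double cover of the grid and application to the uniform spanning tree trunk},
Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{56} (2020), 1841--1868.

\bibitem{Krishnapur} M. Krishnapur, \emph{From random matrices to random
analytic functions}, Ann. Probab. \textbf{37} (2009), 314--346.

\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, \emph{Conformal
invariance of planar loop-erased random walks and uniform spanning trees}, Ann.
Probab. \textbf{32} (2004), 939--995.

\bibitem{MV} G. Masbaum and A. Vaintrob, \emph{A new matrix-tree theorem}, Int.
Math. Res. Not. (2002), no.~27, 1397--1426.

\bibitem{PV} Y. Peres and B. Vir\'ag, \emph{Zeros of the i.i.d.\ Gaussian power
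series: a conformally invariant determinantal process}, Acta Math.
\textbf{194} (2005), 1--35.

\bibitem{SK} M. Sato and M. Katori, \emph{Determinantal correlations of
Brownian paths in the plane with nonintersection condition on their loop-erased
parts}, Phys. Rev. E \textbf{83} (2011), 041127.

\bibitem{Schramm} O. Schramm, \emph{Scaling limits of loop-erased random walks
and uniform spanning trees}, Israel J. Math. \textbf{118} (2000), 221--288.

\bibitem{Sniady} P. \'Sniady, \emph{Determinant and Pfaffian formulas for
particle annihilation}, arXiv:2602.13183.

\bibitem{TZ} R. Tribe and O. Zaboronski, \emph{Pfaffian formulae for one
dimensional coalescing and annihilating systems}, Electron. J. Probab.
\textbf{16} (2011), 2080--2103.

\bibitem{Tutte} W. T. Tutte, \emph{How to draw a graph}, Proc. London Math.
Soc. (3) \textbf{13} (1963), 743--767.

\bibitem{Wilson} D. B. Wilson, \emph{Generating random spanning trees more
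quickly than the cover time}, Proc. 28th ACM Symposium on the Theory of
Computing (1996), 296--303.

\bibitem{ZS} K. \.Zyczkowski and H.-J. Sommers, \emph{Truncations of random
unitary matrices}, J. Phys. A \textbf{33} (2000), 2045--2057.

\end{thebibliography}

\end{document}
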